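# Generic splitting varieties for all Galois cohomology classes of degree three

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over a field of characteristic zero, every class in $H^3(k,\mathbb Q_p/\mathbb Z_p(2))$ has a $p$-generic splitting variety. As a consequence, the Pfister numbers of quadratic forms of fixed dimension in $I^4$ are bounded up to extensions of odd degree.

## 1. Introduction

All fields have characteristic zero, and $p$ is a prime. A variety is *$p$-isotropic* if it has a closed point of degree prime to $p$. A *$p$-generic splitting variety* for a Galois cohomology class $u$ over $k$ is a smooth projective geometrically integral $k$-variety $X$ such that, for every field extension $K/k$,
$$u_K=0\iff X_K\text{ is }p\text{-isotropic}.$$

### Previous results

Severi–Brauer varieties are generic splitting varieties for all Brauer classes, and Krashen [Kra] treated degree two classes with more general coefficients. For *symbols* of any degree there are Rost's norm varieties [SJ, KM].

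For non-symbols of degree at least three, existence has been open; see [Kra, §2] and the introduction of [DF]. Some small cases follow from quadratic form theory or from the triviality of the kernel of the Rost invariant for groups of low rank [Gar]. For an arbitrary class, the best result is due to Demarche and Florence [DF], who detect its vanishing by a *countable family* of varieties.

A related problem asks whether a form of fixed dimension in $I^n$ is a signed sum of boundedly many $n$-fold Pfister forms. This holds for $n\le3$; see [BRV] for the growth of the bound. It also holds over fields satisfying suitable finiteness hypotheses [Kra]. For $n\geq4$ it is recorded as open in [HOR, §5].

### New results

We settle the existence problem in degree three.

**Theorem A.** *Every $u\in H^3(k,\mathbb Q_p/\mathbb Z_p(2))$, and in particular every $u\in H^3(k,\mu_p^{\otimes2})$, has a $p$-generic splitting variety.*

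The main step is explicit.

**Theorem B.** *Suppose $\mu_p\subset K$. Let $a\in K^\times$, and let $A$ be a central simple $K$-algebra of degree $pr$ and exponent dividing $p$. Then $(a)\cup[A]=0$ if and only if there are a finite extension $K'/K$ of degree prime to $p$ and elements $c_j,x_j\in K'^\times$ with*
$$[A_{K'}]=\sum_{j=1}^r(c_j,x_j),\qquad (a,c_j)=0\quad(1\le j\le r).\tag{1}$$

**Theorem C.** *For every $d$ there is an integer $N(d)$ with the following property. Every $d$-dimensional form in $I^4(K)$, over any field $K$ of characteristic zero, becomes Witt equivalent over a finite extension of odd degree to a signed sum of at most $N(d)$ four-fold Pfister forms.*

I do not treat classes of degree at least four. I also do not remove the odd degree extension in Theorem C, so it answers the Pfister number problem for $I^4$ only up to such extensions.

### Method

Semenov [Se], building on Rost [Ro] and Voevodsky, links the vanishing of a Galois cohomology class to zero-cycles. Milnor operations connect the class with algebraic cycles, and algebraic cobordism and compression to small dimension control the varieties that carry those cycles. He starts from a variety and obtains a class. We use the same link starting from a class.

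A trivialization of $(a)\cup[A]$ yields, through Milnor operations, cobordism classes on a large variety. We compute a characteristic number of their product and compress to a variety of small dimension, where this number forces a zero-cycle of degree prime to $p$.

The computation in §6 borrows from the character theory of Hopkins–Kuhn–Ravenel [HKR]. The recursion in §5 is modelled on Vishik's symmetric operations [Vi]. The henselization argument in §3 was suggested by [EHKSY, Appendix A].

### Standard facts

We use the norm residue theorem and its Beilinson–Lichtenbaum form [MS, V2, V3]. By the moving lemma, $p$-isotropy is a birational invariant of smooth varieties. We also use specialization in the following form.

**(S)** If $Y$ is a smooth integral $k$-variety and $y\in Y$, completion gives a $k$-embedding $k(Y)\subset k(y)((t_1))\cdots((t_s))$. The Galois cohomology of $k(y)$ injects into that of this Laurent series field. If a proper $Y$-scheme becomes $p$-isotropic over that field, its fibre at $y$ is $p$-isotropic.

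We write $\Omega^*$ for algebraic cobordism and $\mathbb L$ for the Lazard ring. From [LM] we use localization, homotopy invariance, the projective bundle theorem and the equality $\Omega^*\otimes_{\mathbb L}\mathbb Z=\mathrm{CH}^*$. We also use that $\Omega_*(X)$ is generated over $\mathbb L$ by projective morphisms $Y\to X$ with $Y$ smooth and $\dim Y\le\dim X$.

## 2. A criterion for $p$-isotropy

In §§2–6, $K$ contains a fixed primitive $p$-th root of unity $\zeta$, which identifies $\mu_p$ with $\mathbb Z/p$. Let $q$ be a power of $p$, sufficiently large in terms of $p$ and $r$ only.

Let $F$ be the Lubin–Tate formal group law over $\mathbb Z_p$ with $[p](z)=pz+z^q$. It commutes with multiplication by $\mu_{q-1}$, so all its terms have degree $\equiv1\pmod{q-1}$. Hence
$$\text{the classifying map }\mathbb L\to\mathbb Z_p\text{ kills }\mathbb L_i\text{ for }0<i<q-1.\tag{2}$$
Put $E(Y)=\Omega^*(Y)\otimes_{\mathbb L}\mathbb F_p$. This is a Morava $K$-theory, in which $[p](z)=z^q$.

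Let $U=(\mathbb A^q\setminus0)/\mu_p$, the complement of the zero section in $\mathcal O(-p)$ over $\mathbb P^{q-1}$. Put $B=U^{2r}$ and $P=(\mathbb P^{q-1})^{2r}$.

The variety $B$ carries $2r$ tautological $\mu_p$-torsors. Denote their classes in $H^1$ by $\dot c_j,\dot x_j$, and the first Chern classes of the associated line bundles by $c_j,x_j$. Localization gives
$$E(P)\xrightarrow{\ \sim\ }E(B)=\mathbb F_p[c_1,\dots,c_r,x_1,\dots,x_r]/(c_j^q,x_j^q).\tag{3}$$
This ring is unchanged by extension of the ground field.

**Lemma 2.1.** *Let $f:Z\to B$ be projective, with $Z$ smooth and integral. Let $X$ be a smooth projective variety with $X(K(Z))\ne\emptyset$ and $\dim X<q-1$. If $f_*:E(Z)\to E(B)$ is nonzero, then $X$ is $p$-isotropic.*

*Proof.* The variety $B$ is open in a sum of line bundles over $P$. Compactify these to $\mathbb P^1$-bundles, obtaining a smooth projective variety $\bar B\supset B$ with zero section $s:P\to\bar B$.

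By resolution of singularities, there is a smooth projective $\bar Z$ with morphisms $\bar f:\bar Z\to\bar B$ and $\bar Z\to X$ such that $\bar f^{-1}(B)$ maps projectively and birationally to $Z$ over $B$. Push-forward along this birational map is surjective, since it sends $1$ to a unit. By localization there is therefore $\xi\in E(\bar Z)$ with $(\bar f_*\xi)|_B\ne0$.

By homotopy invariance and (3), $s^*\bar f_*\xi\neq0$. The degree pairing on $E(P)$ is nondegenerate, so for some $g\in E(P)$,
$$\deg\big(\xi\cdot\bar f^*s_*g\big)=\deg\big(g\cdot s^*\bar f_*\xi\big)\ne0.$$
Thus $\deg:E(X)\to\mathbb F_p$ is nonzero. The group $E(X)$ is generated by classes $[Y\to X]$ with $\dim Y<q-1$. By (2), only zero-dimensional $Y$ can have nonzero degree. ∎

## 3. Lifting Milnor operations to cobordism

Fix $s\ge1$. A *marked variety* is a smooth affine variety $S$ with line bundles $L_1,\dots,L_r$ and a class
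$$\eta\in H^2_{\text{ét}}(S^\circ,\mu_{p^s}^{\otimes2})=H^{2,2}(S^\circ,\mathbb Z/p^s).$$
Here $S^\circ\to S$ is the $\mathbb G_m^r$-torsor associated with the $L_j$.

Let $\beta\eta\in H^{3,2}(S^\circ,\mathbb Z/p)$ be the Bockstein of $\eta$. The Milnor operations [V1] give
$$Q_i\beta\eta\in H^{2p^i+2,\,p^i+1}(S^\circ,\mathbb Z/p)=\mathrm{CH}^{p^i+1}(S^\circ)/p.$$
An *$i$-lift* is an element of $\Omega^{p^i+1}(S)$ mapping to this class. Lifts exist, because $\Omega^*(S)\to\mathrm{CH}^*(S^\circ)/p$ is onto. They are not unique, but they can be chosen compatibly.

**Lemma 3.1.** *Let $K'/K$ be finite. Let $S$ be a marked variety over $K$ and $S_0$ a marked variety over $K'$. Suppose $\nu:S_{K'}\to S_0$ pulls the marking of $S_0$ back to that of $S_{K'}$. Then there are $i$-lifts $Y$ on $S$ and $Y_0$ on $S_0$ with $Y_{K'}=\nu^*Y_0$.*

*Proof.* Choose a closed $K$-embedding $S_{K'}\subset\mathbb A^M_K$. Together with the projection and with $\nu$, it gives closed embeddings of $S_{K'}$ into $S\times\mathbb A^M$ and $S_0\times\mathbb A^M$. Glue these two schemes along $S_{K'}$. The result $T_0$ is an affine $K$-scheme of finite type. The line bundles glue. By Mayer–Vietoris for a closed cover, the two étale classes extend to a class on $T_0^\circ$.

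Embed $T_0$ in an affine space, and let $T^h$ be the henselization of that space along $T_0$. The line bundles extend to $T^h$.

By Gabber's theorem [Gab], restriction from $T^h$ to $T_0$ is an isomorphism on étale cohomology with torsion coefficients. Applying the Gysin sequence $r$ times gives the same for their $\mathbb G_m^r$-torsors. Hence the marking extends to $T^h$, and so to an affine étale neighbourhood $T$ of $T_0$.

The variety $T$ is smooth over $K$. Choose an $i$-lift on $T$ and pull it back to $S$ and $S_0$. ∎

## 4. Cycles from a trivialization of $(a)\cup[A]$

### The varieties

A $\mathrm{GL}_m/\mu_p$-torsor $\mathcal T$ has a boundary class $\delta(\mathcal T)\in H^2(-,\mu_p)$, additive under tensor products. It defines a Severi–Brauer scheme $\mathbb P(\mathcal T)$, with a line bundle $L(\mathcal T)$ descended from $\mathcal O(-p)$. On $\mathbb P(\mathcal T)$,
$$\delta(\mathcal T)=\pm c_1(L(\mathcal T))\quad\text{in }H^2(-,\mu_p).\tag{4}$$
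Indeed, the torsor reduces there to the stabilizer of a line, and the action on that line maps the central extension to the Kummer sequence.

Choose a diagonal matrix $D$ and a cyclic permutation matrix $\Sigma$ in $\mathrm{GL}_p$ with $D^p=\Sigma^p=1$ and $D\Sigma=\zeta^{-1}\Sigma D$. They generate a Heisenberg group $H$, with multiplication
$$(\zeta^\tau\Sigma^cD^a)(\zeta^{\tau'}\Sigma^{c'}D^{a'})=\zeta^{\tau+\tau'-ac'}\Sigma^{c+c'}D^{a+a'}.\tag{5}$$
Through $H/\mu_p=(\mathbb Z/p)^2$, two $\mu_p$-torsors $\chi,\chi'$ define a $\mathrm{GL}_p/\mu_p$-torsor $\mathcal T(\chi,\chi')$. Normalize the sign of $\delta$ so that its class is $\chi\cup\chi'$.

Since $A$ has exponent dividing $p$, there is a $\mathrm{GL}_{pr}/\mu_p$-torsor $\mathcal T_A$ over $K$ with class $-[A]$. Over $B$, set
$$\mathcal T_0=\mathcal T_A\otimes\bigotimes_{j=1}^r\mathcal T(\dot c_j,\dot x_j),\qquad \mathcal T_j=\mathcal T((a),\dot c_j)\quad(1\le j\le r).$$
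Put $L_j=L(\mathcal T_j)$, and let
$$f:Z=\mathbb P(\mathcal T_0)\times_B\cdots\times_B\mathbb P(\mathcal T_r)\longrightarrow B.$$

Make the same construction over $\mathbb G_m^{2r}$, using the Kummer torsors of the coordinates. Call the result $X^\circ$, and let $X$ be a smooth projective compactification. Then:

- $X$ is geometrically integral, and $\dim X$ depends only on $p$ and $r$;
- $X^\circ$ has a point over a field exactly when (1) is solvable over it;
- $X^\circ(K(Z))\neq\emptyset$.

We take $q>\dim X+1$. Let $\theta\in E(B)$ be the push-forward of $c_1(L_0)^{r-1}$ from $\mathbb P(\mathcal T_0)$.

**Proposition 4.1.** *Suppose $(a)\cup[A]=0$. Then $f_*E(Z)$ contains $\theta\Phi$ for a polynomial*
$$\Phi=\Delta+(\text{terms of higher degree})\in\mathbb F_p[c,x],$$
*where $\Delta$ is homogeneous of degree $p(p^r-1)$ and*
$$\Delta|_{x_1=0}=0,\qquad \Delta|_{c=0}=\det\big(x_j^{p^i}\big)_{1\le i,j\le r}^{\,p-1}.\tag{6}$$

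*Proof.* **Step 1: a marking.** Choose $s$ with $q^{s-1}>\dim Z$. By Jouanolou's device, there is an affine variety $S$ that is a vector bundle torsor over the $\mathbb G_m$-torsor of $L_0^{p^{s-1}}$ on $Z$. In $E(Z)$,
$$c_1\big(L_0^{p^{s-1}}\big)=c_1(L_0)^{q^{s-1}}=0.$$
So $E(Z)\to E(S)$ is an isomorphism, and remains one over every extension of $K$.

Equip $S$ with $L_1,\dots,L_r$, and put $\Pi=\pi_1(S^\circ)$. We use normalized continuous cochains of $\Pi$. Let $v$ be a Galois cocycle representing $[A]$. Let $\tilde a$ be a $\mu_{p^s}$-valued Kummer cocycle for $a$, and $\dot a$ its reduction modulo $p$. There are cochains $\gamma,\alpha,\tau_j$ with
$$d\gamma=\dot a\cup v,\qquad d\alpha=\sum_j\dot c_j\cup\dot x_j-v,\qquad d\tau_j=\dot a\cup\dot c_j.$$
They are obtained as follows.

- The cochain $\gamma$ comes from $\mathrm{Gal}(\bar K/K)$ and exists by hypothesis.
- The cochain $\alpha$ has values in $\mu_{p^s}$. By (4) and the triviality of $L_0^{p^{s-1}}$, the class $\delta(\mathcal T_0)$ dies in $H^2_{\text{ét}}(S^\circ,\mu_{p^s})$. The group $H^2(\Pi,\mu_{p^s})$ injects into this group, so $\alpha$ exists.
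- If $\tilde B\to B$ is the $(\mathbb Z/p)^2$-torsor $((a),\dot c_j)$, then over $\mathbb P(\mathcal T_j)$ we have $L_j\setminus0=(\tilde B\times(\mathbb A^p\setminus0))/H$. This gives a homomorphism $\Pi\to H$ lifting $(\dot a,\dot c_j)$. By (5), we may take $\tau_j$ to be its central coordinate.

Identify $\mu_p^{\otimes2}$ with the subgroup $\mu_{p^s}\otimes\mu_p$ of $\mu_{p^s}^{\otimes2}$. Then
$$\tilde a\cup\alpha+\sum_j\tau_j\cup\dot x_j-\gamma$$
is a cocycle. Its class $\eta$ makes $S$ a marked variety over $K$.

**Step 2: the marking over $\bar K$.** For $j\ge1$, the structure group of $\mathcal T_j$ reduces over $\bar K$ to $\langle\Sigma\rangle\subset\mathrm{GL}_p$. Hence $\mathbb P(\mathcal T_j)$ becomes the projectivization of a vector bundle, and its tautological line bundle $M_j$ satisfies $M_j^p=L_j$.

Put $h_j=c_1(M_j)$, and let $\dot h_j$ be the class of the $\mu_p$-torsor $M_j\setminus0\to L_j\setminus0$. On the geometric fundamental group, $\tilde a$ and $\gamma$ vanish and $\tau_j=\dot h_j$. Therefore, over some finite extension $K'/K$, which we take to contain $\sqrt{-1}$,
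$$\eta_{K'}=\sum_j\dot h_j\cup\dot x_j.\tag{7}$$

Over $K'$, let $S_0$ be an affine vector bundle torsor over $U^r\times(\mathbb P^M)^r$, with $M$ large. Mark it by the $r$ bundles $\mathcal O(-p)$ and by the right side of (7).

The $x$-projections, together with generating sections of the $M_j^{-1}$, define a map $S_{K'}\to U^r\times(\mathbb P^M)^r$. It lifts to $S_0$ because $S$ is affine. The lift respects the markings.

The Milnor operations are derivations over $K'$. They send $\dot h_j,\dot x_j$ to $h_j^{p^i},x_j^{p^i}$, and they kill Chow classes [V1]. Thus on $S_0^\circ$,
$$Q_i\beta\Big(\sum_j\dot h_j\dot x_j\Big)=D_i:=\sum_j\big(h_jx_j^{p^i}-h_j^{p^i}x_j\big).$$

The $\mathbb L$-algebra $\Omega^*(S_0)$ is generated by the $x_j$ and $h_j$, and
$$\mathrm{CH}^*(S_0^\circ)/p=\mathbb F_p[x,h]/(x_j^q,h_j^{M+1}).$$
So every $i$-lift on $S_0$ has image $D_i+(\text{higher terms})$ in $E(S_0)$. Lemma 3.1 now gives classes $Y_i\in E(S)=E(Z)$, **defined over $K$**, with
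$$(Y_i)_{K'}=D_i+(\text{terms of higher degree in }x,h).$$

**Step 3: push-forward.** Since $E(B)=E(B_{K'})$, we may compute over $K'$. Base change and the projection formula give
$$f_*\Big(c_1(L_0)^{r-1}\prod_{i=1}^rY_i^{p-1}\Big)=\theta\Phi.$$
Here $\Phi$ is the push-forward of a polynomial $\prod_iD_i^{p-1}+(\text{higher terms})$ from the fibre product of $\mathbb P(\mathcal T_1),\dots,\mathbb P(\mathcal T_r)$.

The push-forward of a monomial of degree $m$ comes from $\Omega^{m-r(p-1)}(B)$. It therefore has no terms of degree below $m-r(p-1)$, and its term of that degree is the push-forward in $\mathrm{CH}/p$. So $\Phi$ has the stated form, where $\Delta$ is the Chow push-forward of $\prod_iD_i^{p-1}$. Its degree is
$$(p-1)\sum_{i=1}^r(p^i+1)-r(p-1)=p(p^r-1).$$

Modulo $x_1$, the integrand does not involve $h_1$. This proves the first equality in (6).

For the second, restrict to a geometric point of the $c$-factors of $B$. The projective bundles become trivial and $h_j^p=0$. Then $\Delta|_{c=0}$ is the coefficient of $\prod_jh_j^{p-1}$ in $\prod_i(\sum_jx_j^{p^i}h_j)^{p-1}$. This is the stated power of the determinant, since $\mathrm{GL}_r$ acts on the top degree of $\mathbb F_p[h]/(h_j^p)$ by $\det^{p-1}$. ∎

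It remains to prove that $\theta\Phi\ne0$.

## 5. A sum over a finite field

For indeterminates $x_1,\dots,x_r$, let $V_j$ be the $\mathbb F_p$-span of $x_1,\dots,x_j$. Define
$$\ell_j(z)=\prod_{\chi\in V_j}(z-\chi),\qquad t_j=\ell_{j-1}(x_j),\qquad T_j=-t_j^{p-1},\qquad e_j=T_1\cdots T_j,$$
with $e_0=1$. The polynomials $\ell_j$ are additive. We have the standard identities
$$\ell_j=\ell_{j-1}^p+T_j\ell_{j-1},\qquad \ell_j'=e_j,\qquad T_j=\prod_{\chi\in V_j\setminus V_{j-1}}\chi.$$
By Moore's determinant formula, the second equality in (6) reads $\Delta|_{c=0}=\pm e_r^p$.

Let $\ell_j^{-1}$ denote the inverse power series, and let $[w^n]$ denote the coefficient of $w^n$. Put
$$\rho(x)=[w^{pr}]\big(\ell_r^{-1}(w)\big)^r,\qquad G(x)=\prod_{j=1}^rT_j^{jp+1}\,\frac{t_j}{x_j}.$$
The polynomial $G$ is a product of linear forms and has degree $d_0:=rp^{r+1}-r$.

**Proposition 5.1.** *For $q$ large, $\sum_xG(x)\rho(x)=\pm1$, where $x$ runs over the $\mathbb F_p$-linearly independent tuples in $\mathbb F_q^r$.*

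*Proof.* Write $e_j\ell_j^{-1}(w)=\sum_{i\ge0}b_i^{(j)}w^{p^i}$, so that $b_0^{(j)}=1$.

Give an indeterminate $b_i$ the weight $p^i-1$. Call a polynomial in $\mathbb F_p[b_1,b_2,\dots]$ *$j$-good* if it is homogeneous of weight $j(p-1)$ and its coefficient of $b_1^j$ is $\pm1$. The polynomial
$$P_r=[w^{pr}](w+b_1w^p+b_2w^{p^2}+\cdots)^r$$
is $r$-good. With $\psi_j=t_j/(x_je_{j-1})$, we have
$$G\rho=P_r(b^{(r)})\prod_{j=1}^r\psi_j\,T_j^{j(p-1)+1}.$$

We claim that for each $j$-good $P_j$, with $j\geq1$, there is a $(j-1)$-good $P_{j-1}$ such that
$$\sum_{x_j\in\mathbb F_q\setminus V_{j-1}}\psi_j\,T_j^{j(p-1)+1}P_j(b^{(j)})=P_{j-1}(b^{(j-1)})\tag{8}$$
for large $q$ and all independent $x_1,\dots,x_{j-1}\in\mathbb F_q$. A $0$-good polynomial is $\pm1$. So summing successively over $x_r,\dots,x_1$ will prove the proposition.

To prove the claim, abbreviate $t=t_j$, $b_i=b_i^{(j-1)}$ and $b_i'=b_i^{(j)}$. The recursion for $\ell_j$ gives
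$$\sum_ib_i'(z^p-t^{p-1}z)^{p^i}=-t^{p-1}\sum_ib_iz^{p^i}.$$
Comparing coefficients and telescoping,
$$b_i'=t^{\,p-p^{i+1}}\sum_{l\le i}b_lt^{p^l-1}.\tag{9}$$
Thus $J(t)=T_j^{j(p-1)+1}P_j(b')$ is a Laurent polynomial in $t$ over $\mathbb F_p[b_1,b_2,\dots]$, independent of $q$.

The sum of $\psi_j$ over a nonzero coset of $V_{j-1}$ is $1$, because
$$\sum_{\chi\in V_{j-1}}\frac1{x_j+\chi}=\frac{e_{j-1}}{t_j}.$$
So the left side of (8) is $\sum_{t\in\Lambda\setminus0}J(t)$, where $\Lambda=\ell_{j-1}(\mathbb F_q)$.

Put $\Psi(t)=\prod_{\lambda\in\Lambda}(t-\lambda)$ and $C(t)=\sum_{l\ge0}b_lt^{p^l-1}$. From $\Psi(\ell_{j-1}(z))=z^q-z$ we get
$$\Psi'=-\frac1{e_{j-1}},\qquad \frac{\Psi'}{\Psi}=\frac{1+O(t^{q-1})}{t\,C(t)}.$$
For large $q$, the form $J\,d\Psi/\Psi$ has no residue at infinity. The residue theorem then proves (8) with
$$P_{j-1}=-[t^0]\,\big(J(t)/C(t)\big).$$

We check that this polynomial is $(j-1)$-good. Give $t$ weight $-1$. Then $C$ has weight $0$, and $b_i'$ has weight $p(p^i-1)$ by (9). Hence $P_{j-1}$ is homogeneous of weight
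$$pj(p-1)-(p-1)\big(j(p-1)+1\big)=(j-1)(p-1).$$

To find its coefficient of $b_1^{j-1}$, set $b_l=0$ for $l\geq2$. Then $C=1+b_1t^{p-1}$, and $b_i'=t^{p-p^{i+1}}C$ for all $i\geq1$. A monomial of $P_j$ with $m$ factors contributes its coefficient times
$$\pm[t^0]\big(t^{-(j-1)(p-1)}C^{m-1}\big)=\pm\binom{m-1}{j-1}b_1^{j-1}.$$
Here $1\le m\le j$, and $m=j$ only for the monomial $b_1^j$. The required coefficient is therefore $\pm1$. ∎

## 6. Nonvanishing, and the proof of Theorem B

**Proposition 6.1.** *If $\Phi$ has the form given in Proposition 4.1, then $\theta\Phi\neq0$ in $E(B)$.*

*Proof.* By (3), we may assume that $K$ is algebraically closed. Put $n=pr$ and $\Gamma=\mu_p^{2r}$. Then $\mathbb P(\mathcal T_0)$ is the bundle associated with the action of $\Gamma=(H/\mu_p)^r$ on $\mathbb P(W)$, where
$$W=(K^p)^{\otimes r}\otimes K^n.$$
We identify the character group $\hat\Gamma$ with the space of $\mathbb F_p$-linear forms in $c,x$.

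**Step 1: an integral trace.** The equivariant cobordism ring of a point [Kri] is
$$\Omega_\Gamma^*=\mathbb L[[c,x]]/([p]c_j,[p]x_j).$$
The law $F$ maps it to
$$R=\mathbb Z_p[[c,x]]/(pc_j+c_j^q,\ px_j+x_j^q).$$
The ring $R$ is free over $\mathbb Z_p$ on the monomials with all exponents below $q$, and $R/p=E(B)$. The equivariant push-forward of $c_1(\mathcal O(-p))^{r-1}$ from $\mathbb P(W)$ gives a lift $\tilde\theta\in R$ of $\theta$.

Choose $\pi$ with $\pi^{q-1}=-p$, and put $O=\mathbb Z_p[\mu_{q-1},\pi]$. The $p$-torsion group of $F$ is $F[p]=\{0\}\cup\pi\mu_{q-1}$. The map $z\mapsto z/\pi\bmod\pi$ is an isomorphism from $F[p]$ to the additive group of $\mathbb F_q$.

Each $\alpha\in\mathrm{Hom}(\hat\Gamma,F[p])=F[p]^{2r}$ defines an evaluation $R\to O$. Put
$$I(\xi)=p^{-2r}\sum_\alpha\xi(\alpha).$$
For $0\le i<q$, the sum $\sum_{z\in F[p]}z^i$ equals $q$, $0$ or $-p(q-1)$. Hence $I(R)\subset\mathbb Z_p$.

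Lift the coefficients of $\Phi$ to obtain $\tilde\Phi\in R$, lifting zero coefficients to zero. It suffices to find $\tilde g\in R$ for which $I(\tilde\theta\tilde\Phi\tilde g)$ is a unit.

**Step 2: the test class.** Set
$$\Theta(c,x)=\prod_{j=1}^r\ \prod_{0\ne\chi\in\langle x_j,\dots,x_r\rangle}(\chi-c_j),\qquad g=\Theta(c,x)\,\frac{G(x)}{\Theta(0,x)\,e_r^p}.$$
A form $\chi\in V_j\setminus V_{j-1}$ occurs at most $j$ times in the product defining $\Theta(0,x)$. Thus $\Theta(0,x)$ divides $\prod_jT_j^j$.

Since $(jp+1)-j-p=(j-1)(p-1)$, the expression $g$ is a product of linear forms, divisible by $\Theta\cdot T_2\cdots T_r$. Moreover,
$$\deg(g\Delta)=d_0,\qquad (g\Delta)|_{c=0}=\pm G,\qquad (g\Delta)|_{x_1=0}=0.\tag{10}$$
Define $\tilde g\in R$ by replacing each linear factor of $g$ by the first Chern class of that character. If $\bar\alpha\in\mathbb F_q^{2r}$ corresponds to $\alpha$, then
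$$(\tilde\Phi\tilde g)(\alpha)\in\pi^{d_0}O,\qquad \pi^{-d_0}(\tilde\Phi\tilde g)(\alpha)\equiv(g\Delta)(\bar\alpha)\pmod\pi.\tag{11}$$

**Step 3: the contributing $\alpha$.** Let $\Gamma_\alpha\subset\Gamma$ be the annihilator of $\ker\alpha$. Evaluation at $\alpha$ factors through $\Omega^*_{\Gamma_\alpha}$, and it sends the Chern class of every nontrivial character of $\Gamma_\alpha$ to a nonzero element. So $\tilde\theta(\alpha)$ is given by the fixed point formula for $\Gamma_\alpha$.

For projective space this formula is elementary. If there is a fixed point, the action lifts to a linear one, and the formula follows from the projective bundle theorem and the Chinese remainder theorem. If there is no fixed point, there is none on the affine variety of rank one idempotents of $W$, which is an equivariant affine bundle over $\mathbb P(W)$. Finitely many semi-invariant functions of nontrivial weights then have no common zero on it. A product of Chern classes of nontrivial characters therefore vanishes on $\mathbb P(W)$, and $\tilde\theta(\alpha)=0$.

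Suppose $\tilde\theta(\alpha)\tilde g(\alpha)\neq0$. In this step, write $c_j,x_j\in\mathbb F_q$ for the coordinates of $\bar\alpha$. The existence of a fixed point forces the commutator pairing to vanish on $\Gamma_\alpha$, so
$$\sum_jc_j\wedge x_j=0\quad\text{in }\textstyle\bigwedge^2_{\mathbb F_p}\mathbb F_q.\tag{12}$$
No linear factor of $g$ vanishes at $\bar\alpha$. Since $T_2\cdots T_r$ divides $g$, there are two cases.

*(i) The elements $x_1,\dots,x_r$ are independent.* By (12), $c_j=\sum_is_{ji}x_i$ for a symmetric matrix $(s_{ji})$ over $\mathbb F_p$. The nonvanishing of $\Theta$ forces $c_1=0$. Symmetry then gives $c_2\in\langle x_2,\dots,x_r\rangle$, so $c_2=0$. Continuing, we get $c=0$.

*(ii) We have $x_1=0$, and $x_2,\dots,x_r$ are independent.* The same argument gives $c_2=\dots=c_r=0$. The factors of $\Theta$ with $j=1$, including $x_1-c_1$, give $c_1\notin\langle x_2,\dots,x_r\rangle$.

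In both cases, $\Gamma_\alpha$ is generated by one of $D,\Sigma$ from each of the $r$ tensor factors. Hence $W$ is a sum of $n$ copies of its regular representation.

**Step 4: the value of $\tilde\theta$.** In these two cases the fixed locus consists of $p^r$ copies of $\mathbb P^{n-1}$. Each has normal bundle $\bigoplus_{\chi\ne0}(\mathcal O(1)\otimes\chi)^n$, where $\chi$ runs over the nontrivial characters of $\Gamma_\alpha$. The group acts trivially on $\mathcal O(-p)$ over each copy.

Put $\ell(h)=\prod_{z\in\operatorname{im}\alpha}F(h,z)$. The fixed point formula reads
$$\tilde\theta(\alpha)=p^r\operatorname{Res}_{h=0}\frac{[-p](h)^{r-1}\sum_i[\mathbb P^i]h^i}{\ell(h)^n}\,dh.$$
By (2), and because $q>n$, the numerator may be replaced by $(-ph)^{r-1}$. Integration by parts and the substitution $w=\ell(h)$ give
$$\operatorname{Res}\frac{h^{r-1}dh}{\ell^n}=\frac nr\operatorname{Res}\frac{h^r\,d\ell}{\ell^{n+1}}=p\,[w^n]\big(\ell^{-1}(w)\big)^r.$$

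The series $\hat\ell(z)=\pi^{-p^r}\ell(\pi z)$ lies in $O[[z]]$. It reduces to $\prod_{\chi\in\operatorname{im}\bar\alpha}(z+\chi)$, so its linear coefficient is a unit. Since $np^r-r=d_0$,
$$\tilde\theta(\alpha)=(-1)^{r-1}p^{2r}\pi^{-d_0}\,[w^n]\big(\hat\ell^{-1}(w)\big)^r.\tag{13}$$
The last factor lies in $O$. In case (i) it reduces to $\rho(x)$.

**Step 5: summation.** By (10), (11) and (13), the terms of type (ii) contribute $0$ modulo $\pi$. The terms of type (i) give
$$I(\tilde\theta\tilde\Phi\tilde g)\equiv\pm\sum_{x\text{ independent}}G(x)\rho(x)\pmod\pi.$$
This is $\pm1$ by Proposition 5.1. ∎

**Proof of Theorem B.** If $(a)\cup[A]=0$, Propositions 4.1 and 6.1 show that $f_*\ne0$. By Lemma 2.1, $X$ is $p$-isotropic. Hence so is $X^\circ$, which gives (1).

Conversely, (1) implies that $(a)\cup[A]$ dies over $K'$. It then vanishes over $K$ by transfer. ∎

The construction of $X^\circ$ commutes with field extension. Therefore:

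**Corollary 6.2.** *For any $a$ and $A$ as in Theorem B, the variety $X$ is a $p$-generic splitting variety for $(a)\cup[A]$.*

## 7. Proof of Theorem A

Call a smooth projective geometrically integral variety $Y$ *admissible for $u$* if $Y_K$ is $p$-isotropic whenever $u_K=0$. By (S) and transfer, an admissible $Y$ is $p$-generic exactly when $u_{k(Y)}=0$.

To test admissibility, we may replace $K$ by the fixed field of a Sylow pro-$p$ subgroup of its absolute Galois group. Over such a *$p$-special* field, and over its finite extensions, $p$-isotropic varieties have rational points.

**Lemma 7.1.**

1. *If $k'/k$ is finite and $Y'$ is $p$-generic for $u_{k'}$, then the Weil restriction $Y=R_{k'/k}Y'$ is admissible for $u$, and $u_{k'(Y)}=0$.*
2. *If $Y$ is admissible for $u$ and $u_{k(Y)}$ has a $p$-generic splitting variety, then so does $u$.*

*Proof.* (1) The variety $Y$ is smooth, projective and geometrically integral. If $K$ is $p$-special and splits $u$, then $Y'$ has a point over each factor of $K\otimes_kk'$. Thus $Y(K)\ne\emptyset$. The morphism $Y_{k'}\to Y'$ gives the last assertion.

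(2) Let $X'$ be $p$-generic over $k(Y)$. Choose a smooth projective $k$-model $X$ of its function field, with a morphism $X\to Y$. Then $X$ is geometrically integral and $u_{k(X)}=0$.

Let $K$ be $p$-special and split $u$. Then $Y$ has a $K$-point, and the generic fibre of $X_K\to Y_K$ is $p$-isotropic. By (S), so is the fibre over that point. ∎

We also use the exact sequence
$$H^2(k,\mathbb Z/p)\xrightarrow{(a)\cup}H^3(k,\mathbb Z/p)\longrightarrow H^3(k(\sqrt[p]a),\mathbb Z/p),\tag{14}$$
valid when $\mu_p\subset k$. For $p$-special fields this follows from [MS] and [V2, Proposition 5.2]. The general case follows by transfer.

**Proof of Theorem A.** First suppose that $\mu_p\subset k$ and $u\in H^3(k,\mu_p^{\otimes2})$. Write $u$ as a sum of $m$ symbols. We induct on $m$, for all such fields at once. For $m=0$, take $\operatorname{Spec}k$.

Let $a$ be the first entry of the last symbol, and put $k'=k(\sqrt[p]a)$. Then $u_{k'}$ is a sum of $m-1$ symbols. By induction and Lemma 7.1(1), there is an admissible $Y$ such that $u$ dies over $k(Y)(\sqrt[p]a)$. By (14), $u_{k(Y)}=(a)\cup[A]$ for some algebra $A$ of exponent dividing $p$. Corollary 6.2 and Lemma 7.1(2) complete the induction.

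If $\mu_p\not\subset k$, apply Lemma 7.1(1) to $k'=k(\mu_p)$. Since $[k':k]$ is prime to $p$, the resulting $Y$ satisfies $u_{k(Y)}=0$, so it is $p$-generic.

Finally, let $u\in H^3(k,\mathbb Q_p/\mathbb Z_p(2))$. Over every field, $H^3(-,\mu_p^{\otimes2})$ is the $p$-torsion subgroup of $H^3(-,\mathbb Q_p/\mathbb Z_p(2))$, by [MS]. We induct on the order of $u$. A $p$-generic splitting variety $Y$ for $pu$ is admissible for $u$, and $u_{k(Y)}$ is killed by $p$. Apply the case already proved and Lemma 7.1(2). ∎

## 8. Torsors with vanishing invariant, and Pfister numbers

**Proposition 8.1.** *Let $\mathbf G$ be a linear algebraic group over $k$, and let $\iota$ be a cohomological invariant of $\mathbf G$ with values in $H^3(-,\mathbb Q_p/\mathbb Z_p(2))$. There is a $\mathbf G$-torsor $\mathcal P$ over a smooth $k$-variety $\mathcal X$ such that:*

1. *$\iota(\mathcal P_x)=0$ for every point $x\in\mathcal X$;*
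2. *every $\mathbf G$-torsor with trivial invariant over a field $K\supset k$ becomes a specialization of $\mathcal P$ over a finite extension of degree prime to $p$.*

*Proof.* Take a versal torsor over a smooth integral variety $Y$. Every torsor over $K$ is its fibre at a $K$-point of any prescribed dense open subset of $Y$ [GMS, Part I, §5].

Apply Theorem A to the invariant of the generic fibre. After shrinking $Y$, the resulting variety spreads out to a smooth projective morphism $\mathcal X\to Y$, with $\mathcal X$ integral. Let $\mathcal P$ be the pull-back of the versal torsor.

By Hensel's lemma, a torsor over the completed local ring of a smooth variety is constant. So its invariant at the closed point vanishes exactly when its generic invariant vanishes over the Laurent series field in (S). Since $\iota(\mathcal P)$ vanishes at the generic point of $\mathcal X$, this proves (1).

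Now let $y\in Y(K)$ represent a torsor with trivial invariant. The same observation, applied to $Y_K$, shows that the generic fibre of $\mathcal X\to Y$ becomes $p$-isotropic over the Laurent series field at $y$. By (S), $\mathcal X_y$ is $p$-isotropic. This proves (2). ∎

For example, take $p=2$ and the split group of type $E_8$. The torsors whose Rost invariant has trivial even part, on which Semenov's degree five invariant is defined, arise from a single family of finite type up to odd degree extensions.

**Proof of Theorem C.** The dimension $d$ is even, and after adding hyperbolic planes we may assume $d\geq16$. The forms arising from torsors under the split group $\mathrm{Spin}_d$ are exactly the $d$-dimensional forms in $I^3$. The Arason invariant $e_3:I^3\to H^3(-,\mathbb Z/2)$ has kernel $I^4$; see [OVV].

Apply Proposition 8.1 to this invariant, with $k=\mathbb Q$ and $p=2$. We obtain a quadratic form $\varphi$ over $\mathcal X$ with $\varphi_x\in I^4(\mathbb Q(x))$ for all $x$. Every $d$-dimensional form in $I^4(K)$ is a specialization of $\varphi$ after an odd degree extension.

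At the generic point of any integral closed subvariety of $\mathcal X$, the form $\varphi$ is Witt equivalent to a finite signed sum of four-fold Pfister forms. This identity spreads to a dense open subset of that subvariety. By Noetherian induction, one number $N(d)$ of summands suffices at all points of $\mathcal X$. ∎
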